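\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\Sym{\operatorname{Sym}}
\def\Pic{\operatorname{Pic}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\I{{\mathcal I}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\N{{\mathcal N}}
\def\O{{\mathcal O}}
\def\Q{{\mathcal Q}}
\def\*{\otimes}
\def\w{{\textstyle\bigwedge}}

\begin{document}

\title[Secant loci and syzygies on abelian surfaces]{Secant loci and syzygies of line bundles of degree zero on abelian surfaces}
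\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Voisin and of Aprodu and Farkas, the syzygies of a polarized $K3$ surface remain linear for as long as its degree and Picard lattice allow. We prove a counterpart for nontrivial line bundles of degree zero on an arbitrary polarized abelian surface $(S,L)$. If $h^0(L)\geq 2p+6$ and $L$ is numerically $(p+4)$-connected, then the module of sections of every such line bundle has a linear resolution for $p$ steps. Earlier criteria required $h^0(L)>(p+2)^2$. Neither of our two bounds can be lowered by more than one. For a general surface of type $(1,n)$ and a general line bundle of degree zero we obtain all the graded Betti numbers. The proof rests on a vanishing theorem for Koszul cohomology on arbitrary surfaces, and on a bound for the dimension of secant loci that is closely related to the regularity of Severi varieties.
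\end{abstract}

\maketitle

\section{Introduction}

Three subjects stand out in the projective geometry of $K3$ surfaces: Severi varieties, Brill-Noether theory and syzygies. Knutsen, Lelli-Chiesa and Mongardi \cite{KLM} developed the first two for abelian surfaces. This paper is about the third. The model is Voisin's theorem \cite{V1,V2}, according to which the minimal free resolution of a general polarized $K3$ surface is linear up to its middle, together with the extension to all $K3$ surfaces by Aprodu and Farkas \cite{AF}, where the only further obstructions are decompositions of the polarization with small intersection number.

Let $(S,L)$ be a complex polarized abelian surface and set $n:=h^0(L)=L^2/2$. For a general surface of type $(1,n)$, Gross and Popescu \cite{GP} conjectured that the resolution is linear for about $n/2$ steps. Linearity for $p$ steps was proved under various assumptions by Pareschi \cite{Pa}, K\"uronya and Lozovanu \cite{KL}, Caucci \cite{Ca}, Ito \cite{It} and Rojas \cite{Ro}. All these assumptions force $n>(p+2)^2$. In the last three papers the reason is that one asks the basepoint-freeness threshold of \cite{JP} to be smaller than $1/(p+2)$, whereas it is never smaller than $1/\sqrt n$ (see \cite{La} for recent computations of this invariant).

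The homogeneous coordinate ring of a $K3$ surface is Cohen-Macaulay. That of an abelian surface is not, because $H^1(\O_S)\neq 0$. The Cohen-Macaulay modules coming from $\Pic^0(S)$ are instead
\[
R(\eta):=\bigoplus_q H^0(S,\eta\* L^q),\qquad \eta\in\Pic^0(S),\ \eta\not\simeq\O_S,
\]
and we show that they behave much as in the $K3$ case. We write $K_{p,q}(S,\eta;L)$ for the space of $p$-th syzygies of degree $p+q$ of $R(\eta)$ over $\Sym H^0(L)$, and $b_{p,q}(\eta)$ for its dimension. When $L$ is globally generated, only $q=1,2$ occur. Recall that $L$ is {\it $\kappa$-connected} if $D_1\cdot D_2\geq\kappa$ whenever $L$ is numerically equivalent to the sum of two nonzero effective divisors $D_1$ and $D_2$. If there is no such decomposition, we call $L$ {\it indecomposable}; this holds for a general surface of type $(1,n)$. Our main result is the following:

\begin{thm}\label{thm:main}
Let $(S,L)$ be any polarized abelian surface and let $p\geq 0$. If $n\geq 2p+6$ and $L$ is $(p+4)$-connected, then
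\[
K_{p,2}(S,\eta;L)=0\quad\text{for every nontrivial }\eta\in\Pic^0(S).
\]
Thus $R(\eta)$ is generated in degree one and has a linear resolution for $p$ steps.
\end{thm}

No generality is assumed of $S$, $L$ or $\eta$. The hypotheses hold as soon as $L$ is $(p+2)$-very ample (cf. Remark \ref{rem:veryample}). They are also close to being necessary:

\begin{thm}\label{thm:nec}
Let $L$ be globally generated and let $0\leq p\leq n-3$. Then $K_{p,2}(S,\eta;L)\neq 0$ for some nontrivial $\eta\in\Pic^0(S)$ in each of the following cases:
\begin{itemize}
\item[(i)] $n\leq 2p+4$;
\item[(ii)] $S$ contains an elliptic curve $F$ with $L\cdot F\leq p+2$.
\end{itemize}
\end{thm}

If $L$ is indecomposable and $n$ is even, the two theorems together cover all values of $p$. For Picard number one, they then say that $K_{p,2}$ vanishes for all nontrivial $\eta$ precisely when $L$ is $(p+1)$-very ample (cf. \cite{BS}). If $n$ is odd, one value of $p$ is left. We settle it for general $S$ and $\eta$, and so obtain the analogue of Voisin's theorem:

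\begin{thm}\label{thm:betti}
Let $L$ be of type $(1,n)$ with $n\geq 4$. The formulas
\[
b_{p,1}(\eta)=n\max\Big\{0,\binom{n-3}{p}-\binom{n-3}{p-1}\Big\},
\]
\[
b_{p,2}(\eta)=n\max\Big\{0,\binom{n-3}{p}-\binom{n-3}{p+1}\Big\}
\]
give $b_{p,q}(\eta)$ in the following cases:
\begin{itemize}
\item[(i)] for every indecomposable $L$ and every nontrivial $\eta$, if $|2(p+q)-n|\geq 2$;
\item[(ii)] for all $p$ and $q=1,2$, if the triple $(S,L,\eta)$ is general.
\end{itemize}
\end{thm}

The trivial bundle has to be excluded from Theorem \ref{thm:main}. For $n=6$ and $p=0$, for instance, $\Sym^2H^0(L)$ has dimension $21$ while $h^0(L^2)=24$. In particular, we make no claim on the conjecture of Gross and Popescu itself. What follows from Theorem \ref{thm:main} is that, in the whole range of that conjecture, the origin is the only point of $\Pic^0(S)$ where nonlinear syzygies can occur (cf. Remark \ref{rem:Mreg}).

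Theorem \ref{thm:main} is deduced from a statement about arbitrary surfaces. Let $X$ be a smooth projective surface, $X^{[c]}$ its Hilbert scheme of $c$ points, $B$ a line bundle on $X$ and $W\subseteq H^0(B)$ a subspace. We consider the {\it secant locus}
\[
Y_c(W):=\big\{(Z,[e])\;|\;Z\in X^{[c]},\ 0\neq e\in H^0(B|_Z)^\vee,\ e|_W=0\big\},
\]
which parametrizes subschemes imposing dependent conditions on $W$, along with a linear relation among these conditions. Its expected dimension is $3c-1-\dim W$.

\begin{thm}\label{thm:van}
Let $L$ be a line bundle on $X$ such that $H^i(L\* B^{-1})=0$ for all $i$, and let $c\geq1$. Assume that
\[
\dim W\leq 2c\qquad\text{and}\qquad\dim Y_c(W)\leq 3c-1-\dim W.
\]
Then the Koszul differential $\w^cH^0(L)\* W\to\w^{c-1}H^0(L)\* H^0(L\* B)$ is injective.
\end{thm}

Green's vanishing theorem \cite[Thm. 3.a.1]{Gr} gives injectivity for $\dim W\leq c$. Theorem \ref{thm:van} doubles this range under a geometric assumption.

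\subsection{Methods of proof}
As in \cite{V1}, we view syzygies as sections of vector bundles on a Hilbert scheme, and as in \cite{EL} we use the evaluation map of $B$ rather than that of $L$. If $Y_c(W)$ has the expected dimension, it is a complete intersection in a projective bundle over $X^{[c]}$, and its Koszul complex reduces Theorem \ref{thm:van} to a statement on symmetric powers of a tautological bundle. A reduction of this kind was used for curves by Agostini \cite{Ag}. The statement we need is that a product of fewer than $c$ tautological bundles on $X^{[c]}$ has no cohomology once it is twisted by a line bundle without cohomology on $X$ (cf. Proposition \ref{prop:acyclic}). For at most two factors this follows from the formulas in \cite{Sc}. We prove it for any number of factors by running the induction of \cite{EGL} in the derived category.

It remains to bound the secant loci of an abelian surface. A pair $(Z,[e])$, with $Z$ minimal, is obstructed only if some curve in $|B|$ is singular along $Z$. Nodes of irreducible curves impose independent conditions, which is the regularity of Severi varieties \cite{LS}, \cite[\S 3]{KLM}, so one expects such a curve to break up. We make this precise by showing that the rank two bundle attached to $(Z,[e])$ is not simple when the relation $e$ is unique. The remaining count of parameters is in the tradition of \cite{DM,CP,AF}.

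Only Theorem \ref{thm:betti}(ii), which is the easiest of our existence statements, is obtained by degeneration. It uses the semiabelian surface of \cite[\S 2]{KLM}.

\subsection{Plan of the paper}
In \S\ref{sec:koszul} we collect the formal properties of the groups $K_{p,q}(S,\eta;L)$. Tautological bundles are studied in \S\ref{sec:taut}, where Theorem \ref{thm:van} is proved. The dimension of secant loci is bounded in \S\ref{sec:secant}. Theorems \ref{thm:main}, \ref{thm:nec} and \ref{thm:betti}(i) are proved in \S\ref{sec:syz}, and Theorem \ref{thm:betti}(ii) in \S\ref{sec:deg}.

\section{Koszul cohomology of line bundles of degree zero}\label{sec:koszul}

In this section $L$ is an ample and globally generated line bundle on an abelian surface $S$, and $V:=H^0(L)$. The group $K_{p,q}(S,\eta;L)$ is the cohomology of
\[
\w^{p+1}V\* H^0(\eta\* L^{q-1})\to\w^pV\* H^0(\eta\* L^q)\to\w^{p-1}V\* H^0(\eta\* L^{q+1}).
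\]
We denote by $M_L$ the kernel of $V\*\O_S\to L$. It has rank $n-1$ and determinant $L^{-1}$. The following facts are standard (cf. \cite{Gr}).

\begin{lemma}\label{lemma:formal}
Let $\eta\in\Pic^0(S)$ be nontrivial. Then $K_{p,q}(S,\eta;L)=0$ for $q\neq1,2$, and the following hold:
\begin{itemize}
\item[(i)] $K_{p,1}(S,\eta;L)\simeq H^0(\w^pM_L\* L\*\eta)$;
\item[(ii)] $K_{p,2}(S,\eta;L)\simeq H^1(\w^{p+1}M_L\* L\*\eta)\simeq K_{n-3-p,1}(S,\eta^{-1};L)^\vee$;
\item[(iii)] $b_{p+1,1}(\eta)-b_{p,2}(\eta)=n\binom{n-3}{p+1}-n\binom{n-3}{p}$;
\item[(iv)] if $K_{p,2}(S,\eta;L)\neq0$, then $K_{p',2}(S,\eta;L)\neq 0$ for $p\leq p'\leq n-3$.
\end{itemize}
\end{lemma}

\begin{proof}
The bundle $\eta\* L^q$ has no sections for $q\leq0$ and no higher cohomology for $q\geq0$. We twist the sequences
\begin{equation}\label{eq:wedge}
0\to\w^{i+1}M_L\to\w^{i+1}V\*\O_S\to\w^iM_L\* L\to0
\end{equation}
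by these bundles. This gives (i) and, for $q\geq2$,
\[
K_{p,q}(S,\eta;L)\simeq H^1(\w^{p+1}M_L\* L^{q-1}\*\eta)\simeq H^2(\w^{p+2}M_L\* L^{q-2}\*\eta).
\]
For $q\geq3$ the last group is a quotient of $\w^{p+3}V\* H^2(L^{q-3}\*\eta)=0$. For $q=2$, Serre duality and the isomorphism $\w^{p+2}M_L^\vee\simeq\w^{n-3-p}M_L\* L$ give (ii). The Hilbert series of $R(\eta)$ is $nt(1+t)/(1-t)^3$, so
\[
\sum_{p,q}(-1)^pb_{p,q}(\eta)t^{p+q}=nt(1+t)(1-t)^{n-3},
\]
which is (iii). Finally, (iv) follows from (i), (ii) and the inclusions $\w^{i+1}M_L\subset V\*\w^iM_L$.
\end{proof}

\section{Tautological bundles on Hilbert schemes}\label{sec:taut}

Let $X$ be a smooth connected projective surface, and let $\Xi_c\subset X\times X^{[c]}$ be the universal subscheme, with ideal sheaf $\I_c$. For a vector bundle $F$ on $X$, the tautological bundle $F^{[c]}$ has fiber $H^0(F|_Z)$ at $Z$. For a line bundle $\alpha$, we let $\alpha^{(c)}$ be the pull-back to $X^{[c]}$ of the line bundle on $\Sym^c(X)$ induced by $\alpha^{\boxtimes c}$. One has
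\begin{equation}\label{eq:det}
\det\alpha^{[c]}\simeq\alpha^{(c)}\*\det\O_X^{[c]},\qquad\omega_{X^{[c]}}\simeq\omega_X^{(c)}.
\end{equation}
We call a complex of sheaves {\it acyclic} if all its hypercohomology groups vanish, including the one in degree zero.

\subsection{An acyclicity statement}
In this subsection, pull-backs and tensor products are derived.

\begin{prop}\label{prop:acyclic}
Let $\alpha$ be an acyclic line bundle on $X$, and let $F_1,\ldots,F_q$ be vector bundles on $X$, with $0\leq q<c$. Then $\alpha^{(c)}\* F_1^{[c]}\*\cdots\* F_q^{[c]}$ is acyclic.
\end{prop}

The proof uses, for $c\geq 2$, the nested Hilbert scheme $H$ of pairs $Z'\subset Z$ of lengths $c-1$ and $c$. Let $\rho:H\to X$ send a pair to its residual point, and consider the maps
\[
\varphi=(\rho,Z'):H\to X\times X^{[c-1]},\qquad\psi=(\rho,Z):H\to X\times X^{[c]}.
\]
We need three known facts.
\begin{itemize}
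\item[(a)] $H$ is smooth and irreducible of dimension $2c$, and $\varphi$ identifies it with the projectivization $\PP(\I_{c-1})$ of rank one quotients \cite{Ch,ES}.
\item[(b)] Let $\L$ be the universal quotient line bundle on $H$ and $\gamma:H\to X\times H$ the graph of $\rho$. The pull-backs of the two ideal sheaves to $X\times H$ fit in an exact sequence $0\to\I_c\to\I_{c-1}\to\gamma_*\L\to0$ \cite{EGL}.
\item[(c)] $\Xi_c$ has rational singularities \cite{So}. As $\psi$ is birational onto $\Xi_c$, this gives $R\psi_*\O_H\simeq\O_{\Xi_c}$.
\end{itemize}

\begin{lemma}\label{lemma:summand}
For $a\geq0$, the complex $R\varphi_*\L^a$ is a direct summand of $\I_{c-1}^{\* a}$.
\end{lemma}

\begin{proof}
Since $\Xi_{c-1}$ is Cohen-Macaulay of codimension two, there is a resolution $0\to\A\to\B\to\I_{c-1}\to0$ by vector bundles of ranks $r$ and $r+1$. By (a), $H$ is the zero scheme of a section of $\A^\vee(1)$ on $\PP(\B)$, and it has codimension $r$. Hence $\L^a$ has a Koszul resolution with terms $\w^i\A\*\O(a-i)$, $0\leq i\leq r$. These have no higher direct images, because $a-i\geq-r$. So $R\varphi_*\L^a$ is represented by the complex with terms $\w^i\A\*\Sym^{a-i}\B$. This is the $a$-th symmetric power of the complex $[\A\to\B]$, and in characteristic zero it is a summand of the $a$-th tensor power.
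\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:acyclic}]
For $x\in X$, let $\I_{c,x}$ and $\Q_{c,x}$ be the restrictions of $\I_c$ and $\O_{\Xi_c}$ to $\{x\}\times X^{[c]}$. They sit in a triangle
\begin{equation}\label{eq:tri}
\I_{c,x}\to\O_{X^{[c]}}\to\Q_{c,x}.
\end{equation}

\begin{claim}\label{claim}
If $q<c$, then $\alpha^{(c)}\*\I_{c,x_1}\*\cdots\*\I_{c,x_q}$ is acyclic for all $x_1,\ldots,x_q\in X$, not necessarily distinct.
\end{claim}

Assume this for the moment. By \eqref{eq:tri}, the complexes $\alpha^{(c)}\*\Q_{c,x_1}\*\cdots\*\Q_{c,x_q}$ are then acyclic too. On $X^q\times X^{[c]}$, take the tensor product of $\alpha^{(c)}$ with the $q$ pull-backs of $\O_{\Xi_c}$, and let $\mathcal T$ be its derived direct image on $X^q$. By base change all derived fibers of $\mathcal T$ vanish, so $\mathcal T=0$. The K\"unneth and projection formulas give
\[
R\Gamma\big(\alpha^{(c)}\* F_1^{[c]}\*\cdots\* F_q^{[c]}\big)\simeq R\Gamma\big(X^q,\mathcal T\*(F_1\boxtimes\cdots\boxtimes F_q)\big)=0.
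\]

We prove the claim by induction on $q$, for all $c$ at once. Since $\Sym^c(X)$ has rational singularities, the cohomology of $\alpha^{(c)}$ is a summand of $H^*(\alpha)^{\* c}=0$. This is the case $q=0$.

Let $q\geq1$. Set $x:=x_q$ and $\G:=\alpha^{(c)}\*\bigotimes_{i<q}\I_{c,x_i}$. The complex $\G$ is acyclic by induction, so by \eqref{eq:tri} it is enough to show that $\G\*\Q_{c,x}$ is acyclic. For $y\in X$ put $\delta_y:=\rho^*\CC_y$, where $\CC_y$ is the skyscraper sheaf. We omit the other pull-backs to $H$ from the notation. By (c) and the projection formula,
\[
R\Gamma(X^{[c]},\G\*\Q_{c,x})\simeq R\Gamma(H,\G\*\delta_x).
\]
On $H$ we have $\alpha^{(c)}\simeq\alpha^{(c-1)}\*\rho^*\alpha$ and $\rho^*\alpha\*\delta_x\simeq\delta_x$. Restricting (b) to $\{y\}\times H$ gives a triangle
\[
\I_{c,y}\to\I_{c-1,y}\to\L\*\delta_y.
\]
Moreover, $\delta_y\*\delta_x=\rho^*(\CC_y\*\CC_x)$ is zero if $y\neq x$, and is a direct sum of shifts of $\delta_x$ if $y=x$. It follows that $\G\*\delta_x$ is an iterated extension of shifts of the complexes
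\[
\alpha^{(c-1)}\*\delta_x\*\L^a\*\bigotimes_{i\in J}\I_{c-1,x_i},\qquad J\subseteq\{1,\ldots,q-1\},\quad a+|J|=q-1.
\]
We push these forward by $\varphi$. By Lemma \ref{lemma:summand}, the cohomology of each of them is a summand of that of
\[
\alpha^{(c-1)}\*\I_{c-1,x}^{\* a}\*\bigotimes_{i\in J}\I_{c-1,x_i}
\]
on $X^{[c-1]}$. Here there are $q-1<c-1$ ideal factors, so this complex is acyclic by induction.
\end{proof}

\subsection{The vanishing theorem}
Let $\pi:P\to X^{[c]}$ be the bundle of rank one quotients of $B^{[c]}$. It is smooth of dimension $3c-1$, its points are the pairs $(Z,[e])$ with $0\neq e\in H^0(B|_Z)^\vee$, and $\pi_*\O_P(1)=B^{[c]}$. Every element of $W$ defines a section of $\O_P(1)$, and $Y_c(W)$ is the common zero scheme of these sections.

\begin{proof}[Proof of Theorem \ref{thm:van}]
Set $w:=\dim W$, $V:=H^0(L)$ and $\N:=\det L^{[c]}$. An element $f\in\w^cV$ can be seen as an alternating section $f(x_1,\ldots,x_c)$ of $L^{\boxtimes c}$. It defines a section of $\N$, with value $f(x_1,\ldots,x_c)$ at a reduced subscheme $\{x_1,\ldots,x_c\}$. In particular, $\w^cV\to H^0(\N)$ is injective.

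Let $\sum_if_i\* w_i$ be in the kernel of the Koszul differential. This means that
\[
\sum_if_i(x_1,\ldots,x_c)\,w_i(x_1)=0\quad\text{on }X^c.
\]
Therefore its image under
\[
\mu:H^0(\N)\* W\to H^0(\N\* B^{[c]})=H^0(P,\pi^*\N(1))
\]
vanishes at all reduced subschemes, and so is zero. Thus it suffices to prove that $\mu$ is injective.

We have $\ker\mu=H^0(\K)$, where $\K$ is the kernel of $W\*\pi^*\N\to\pi^*\N(1)$. By assumption, $Y_c(W)$ is empty or of codimension $w$ in $P$. Hence the Koszul complex provides an exact sequence
\[
0\to\w^wW\*\pi^*\N(1-w)\to\cdots\to\w^2W\*\pi^*\N(-1)\to\K\to0.
\]
We finish by checking that $\pi^*\N(-j)$ is acyclic for $1\leq j\leq w-1$. For $j<c$ it has no cohomology on the fibers of $\pi$. For $j=c+i$ with $i\geq0$, relative duality and \eqref{eq:det} give
\[
R\pi_*\big(\pi^*\N(-j)\big)\simeq(\Sym^iB^{[c]})^\vee\*(L\* B^{-1})^{(c)}[1-c].
\]
Up to a shift, the Serre dual of this complex is $\Sym^iB^{[c]}\*\alpha^{(c)}$, where the line bundle $\alpha:=\omega_X\* B\* L^{-1}$ is acyclic. Now $\Sym^iB^{[c]}$ is a summand of $(B^{[c]})^{\* i}$ and $i\leq w-1-c<c$, so Proposition \ref{prop:acyclic} applies.
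\end{proof}

\section{Secant loci on abelian surfaces}\label{sec:secant}

Let $B$ be an ample line bundle on an abelian surface $S$, with $h^0(B)=n$, and write $Y_c:=Y_c(H^0(B))$. The empty set has dimension $-\infty$. This section is devoted to the following bound.

\begin{prop}\label{prop:dim}
If $B$ is $\kappa$-connected, with $\kappa\geq 1$, then $\dim Y_c\leq2c-\kappa$ for $1\leq c\leq n+1-\kappa$.
\end{prop}

Since $H^1(B)=0$, the functionals $e\in H^0(B|_Z)^\vee$ vanishing on $H^0(B)$ form the vector space
\[
H^1(\I_Z\* B)^\vee\simeq\Ext^1(\I_Z\* B,\O_S).
\]
We call them {\it relations} on $Z$. A relation is {\it faithful} if it does not factor through a proper subscheme of $Z$, that is, if its annihilator in $\O_Z$ is zero. In that case $e$ generates the $\O_Z$-module $H^0(B|_Z)^\vee$. Hence $Z$ is Gorenstein, and so a local complete intersection, and in the extension
\begin{equation}\label{eq:serre}
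0\longrightarrow\O_S\stackrel{s}{\longrightarrow}\E\stackrel{s\wedge}{\longrightarrow}\I_Z\* B\longrightarrow0
\end{equation}
defined by $e$ the sheaf $\E$ is locally free, with $\det\E\simeq B$ and $c_2(\E)=c$. An arbitrary nonzero relation on $Z$ is a faithful relation on the subscheme $Z'\subseteq Z$ cut out by its annihilator.

\begin{lemma}\label{lemma:add}
Let $Z'\subset S$ be a finite local complete intersection and let $l\geq1$. The subschemes $Z\supset Z'$ with $\I_{Z'}/\I_Z$ of length $l$ form a family of dimension $2l$. Those that are not the disjoint union of $Z'$ and $l$ distinct points form a family of dimension at most $2l-1$.
\end{lemma}

\begin{proof}
The quotients of $\O_S^{\oplus r}$ of length $k\geq1$ supported at a given point depend on $rk-1$ parameters \cite{Br,ELe}. The ideal $\I_{Z'}$ is locally generated by two elements. So a summand of length $k$ of $\I_{Z'}/\I_Z$ contributes at most $2k-1$ parameters if it is supported at a point of $Z'$. If it is supported at a variable point outside $Z'$, it contributes $k+1$ parameters, and $k+1\leq 2k-1$ unless $k=1$.
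\end{proof}

The next lemma is where the trivial tangent bundle of $S$ is used.

\begin{lemma}\label{lemma:simple}
Let $e$ be a faithful relation on $Z$ and assume $h^1(\I_Z\* B)=1$. Then either $Y_c$ is smooth of dimension $3c-1-n$ at $(Z,[e])$, or $\E$ has a nonzero traceless endomorphism.
\end{lemma}

\begin{proof}
If the first alternative fails, there is a nonzero $v\in H^0(B)$ such that the corresponding section of $\O_P(1)$ has zero differential at $(Z,[e])$. Varying $e$, we find $v|_Z=0$. Varying $Z$, we then find $e(\theta(v))=0$ for all $\theta\in\Hom(\I_Z,\O_Z)$. These $\theta$ form an $\O_Z$-module and $e$ is faithful, so $\theta(v)=0$ for all $\theta$. As $\I_Z/\I_Z^2$ is free over $\O_Z$, we conclude that
\[
v\in H^0(\I_Z^2\* B).
\]

Let $\delta$ denote the coboundary maps of \eqref{eq:serre}. We first show that $\delta(v)\in H^1(\O_S)$ is zero. Choose transition functions $g_{ij}$ for $B$, so that $v$ is given by local functions with $v_i=g_{ij}v_j$. Since $B$ is ample, every $\xi\in H^1(\O_S)$ is represented by the cocycle $\partial g_{ij}/g_{ij}$ for some constant vector field $\partial$. We have
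\[
v_i\,\partial g_{ij}/g_{ij}=\partial v_i-g_{ij}\,\partial v_j,
\]
and $\partial v_i\in\I_Z$ because $v_i\in\I_Z^2$. Thus $v\xi=0$ in $H^1(\I_Z\* B)$, and $\delta(v)\cup\xi=\pm\delta(v\xi)=0$. The cup product on $H^1(\O_S)$ is nondegenerate, so $\delta(v)=0$.

Now consider the sequence
\begin{equation}\label{eq:end}
0\to\E^\vee\to\mathcal End_0(\E)\to\I_Z^2\* B\to0,
\end{equation}
where $\mathcal End_0$ stands for traceless endomorphisms and the maps are $\lambda\mapsto\lambda\* s-\frac12\lambda(s)\,\mathrm{id}$ and $\phi\mapsto s\wedge\phi(s)$. It is exact, being locally the standard resolution of the square of a complete intersection ideal. The map $\phi\mapsto\phi(s)$ induces a morphism from \eqref{eq:end} to \eqref{eq:serre}, which is $\frac12s^\vee:\E^\vee\to\O_S$ on the left and the inclusion on the right. Hence the obstruction $o\in H^1(\E^\vee)$ to lifting $v$ in \eqref{eq:end} satisfies $s^\vee(o)=2\delta(v)=0$.

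The map $\delta:H^1(\I_Z\* B)\to H^2(\O_S)$ is the nonzero functional $e$ on a one-dimensional space, so it is injective. Therefore $H^1(\O_S)\to H^1(\E)$ is surjective, and its Serre dual $s^\vee:H^1(\E^\vee)\to H^1(\O_S)$ is injective. So $o=0$, and $v$ lifts to a nonzero traceless endomorphism.
\end{proof}

\begin{lemma}\label{lemma:count}
Let $B$ be $\kappa$-connected, with $\kappa\geq1$, and let $c\geq 1$. The subschemes $Z\in S^{[c]}$ carrying a faithful relation for which $\E$ has a nonzero traceless endomorphism form a family of dimension at most $2c-\kappa$.
\end{lemma}

\begin{proof}
The determinant of such an endomorphism $\phi$ is a constant. If it is nonzero, then $\E=M\oplus N$ is the sum of the two eigenbundles. If it is zero, then $\phi^2=0$ and we let $M$ be the line bundle $\ker\phi$. In both cases there is an exact sequence
\[
0\to M\to\E\to\I_T\* N\to0,\qquad M\* N\simeq B,\qquad c=M\cdot N+l,
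\]
where $N$ is a line bundle and $T$ is a finite subscheme of length $l\geq0$. In the nilpotent case $\phi$ induces a nonzero map $\I_T\* N\to M$, so $H^0(M\* N^{-1})\neq0$.

Let $t\in H^0(\I_T\* N)$ be the image of $s$. If $t=0$, then $s$ is a section of $M$ with finitely many zeros, so $M\simeq\O_S$ and $N\simeq B$. This contradicts $Z\neq\emptyset$ in the split case and $H^0(M\* N^{-1})\neq0$ in the nilpotent case. Thus $t$ defines a divisor $D\in|N|$, which contains $T$ and $Z$ and is therefore nonzero. The bundle $M$ is effective and nontrivial as well: by symmetry in the split case, and because $M\* N^{-1}$ has a section in the nilpotent case. Consequently,
\begin{equation}\label{eq:MN}
M\cdot N\geq\kappa.
\end{equation}

The cokernel of $M\oplus\O_S\to\E$ is isomorphic both to $\I_{T/D}\* N$ and to $\I_{Z/D}\* B$. We obtain a homomorphism $u:\I_{T/D}\to M|_D$ with image $\I_{Z/D}\* M$, so $Z$ is determined by the triple $(D,T,[u])$. For fixed $D$, the subschemes $T\subset D$ depend on at most $l$ parameters, since a component of length $k$ contributes one for its support and at most $k-1$ for its structure \cite{Br}. As $\omega_D\simeq N|_D$, duality and Riemann-Roch on the Gorenstein curve $D$ give
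\[
\dim\Hom(\I_{T/D},M|_D)=h^1(\I_{T/D}\* N\* M^{-1})\leq M\cdot N+l-\tfrac12N^2+h,
\]
where $h:=h^0((N\* M^{-1})|_D)$. Only finitely many numerical classes $N$ occur. If $D$ varies in a family of dimension $d$, the number of parameters for $Z$ is therefore at most
\begin{equation}\label{eq:par}
2c-M\cdot N+\varepsilon,\qquad\varepsilon:=d-\tfrac12N^2-1+h.
\end{equation}

In the split case we may interchange $M$ and $N$. In the nilpotent case, $M$ is ample whenever $N$ is, since effective divisors on $S$ are nef. So it suffices to consider the following three cases.

{\it Case 1: $M$ and $N$ are ample and $H^0(N\* M^{-1})=0$.} Then $h\leq h^1(M^{-1})=0$ and $d\leq\frac12N^2+1$, so $\varepsilon\leq0$.

{\it Case 2: $M\simeq N$.} Then $N$ is one of the finitely many square roots of $B$, so $d\leq\frac12N^2-1$. Also $h=h^0(\O_D)=1$, and hence $\varepsilon<0$.

In these two cases the lemma follows from \eqref{eq:MN} and \eqref{eq:par}.

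{\it Case 3: $N$ is not ample.} Then $D$ is a sum of $k\geq1$ translates of an elliptic curve $F$, so $N^2=0$ and $d\leq k$. The decomposition $B\equiv F+(M+(k-1)F)$ shows that $M\cdot F\geq\kappa$. The sheaf $\O_D$ is filtered by line bundles of degree zero on translates of $F$, and $N\* M^{-1}$ has negative degree on these curves, so $h=0$. Therefore \eqref{eq:par} is at most $2c-k\kappa+k-1\leq2c-\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
We argue by induction on $c$, and divide $Y_c$ into three constructible subsets. The first two are empty for $c=1$.

{\it Pairs with $e$ not faithful.} We stratify this set by the length $c'<c$ of the subscheme $Z'$ on which $e$ is faithful. Each stratum maps to $Y_{c'}$, with fibers of dimension at most $2(c-c')$ by Lemma \ref{lemma:add}. By induction it has dimension at most $2c-\kappa$.

{\it Pairs with $e$ faithful and $r:=h^1(\I_Z\* B)\geq2$.} Fix $r$ and let $\Sigma\subset S^{[c]}$ be the set of the subschemes $Z$ that occur. We have to show that $\dim\Sigma+r-1\leq2c-\kappa$. Let $Y'$ be the set of pairs $(Z,[e'])\in Y_c$ with $Z\in\Sigma$ and $e'$ not faithful. Factoring through a given subscheme of colength one in $Z$ is a single linear condition on $e'$, so
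\[
\dim Y'\geq\dim\Sigma+r-2.
\]
We stratify $Y'$ as before and consider the fiber over a point $(Z',[e'])\in Y_{c'}$. We have $h^0(\I_{Z'}\* B)\geq n-c'\geq c-c'$, so $c-c'$ general points impose independent conditions on $H^0(\I_{Z'}\* B)$. If $Z$ is the union of $Z'$ with such points, every relation on $Z$ factors through $Z'$, and so $Z\notin\Sigma$. By Lemma \ref{lemma:add}, the fiber thus has dimension at most $2(c-c')-1$. By induction $\dim Y'\leq2c-\kappa-1$, as required.

{\it Pairs with $e$ faithful and $h^1(\I_Z\* B)=1$.} Here $[e]$ is determined by $Z$. By Lemmas \ref{lemma:simple} and \ref{lemma:count}, this set has dimension at most $\max\{3c-1-n,\,2c-\kappa\}$, which equals $2c-\kappa$ because $c\leq n+1-\kappa$.
\end{proof}

\section{Syzygies on arbitrary abelian surfaces}\label{sec:syz}

\subsection{Vanishing of nonlinear syzygies}
We can now combine the results of the previous sections.

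\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $\kappa:=p+4$ and $c:=n-3-p=n+1-\kappa$. The assumption $n\geq2p+6$ is equivalent to $n\leq2c$. The base locus of $L$ is $Y_1(H^0(L))$, which is empty by Proposition \ref{prop:dim}. So Lemma \ref{lemma:formal} applies, and $K_{p,2}(S,\eta;L)$ is dual to the kernel of
\[
\w^cH^0(L)\* H^0(B)\to\w^{c-1}H^0(L)\* H^0(L\* B),\qquad B:=L\*\eta^{-1}.
\]
The line bundle $L\* B^{-1}\simeq\eta$ is acyclic and $h^0(B)=n\leq2c$. Moreover, $B$ is $\kappa$-connected, so Proposition \ref{prop:dim} gives
\[
\dim Y_c(H^0(B))\leq2c-\kappa=3c-1-n.
\]
The kernel therefore vanishes by Theorem \ref{thm:van}. The hypotheses for $p$ imply those for all smaller values, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}(i)]
The bundle $L$ is $\kappa$-connected for every $\kappa$, and it is globally generated by Proposition \ref{prop:dim} with $\kappa=3$ and $c=1$. Let $m:=p+q$. If $2m\leq n-2$, then $b_{m-2,2}(\eta)=0$ by Theorem \ref{thm:main}. If $2m\geq n+2$, then $b_{m-1,1}(\eta)=b_{n-2-m,2}(\eta^{-1})=0$ by Lemma \ref{lemma:formal}(ii) and the same theorem. In both cases Lemma \ref{lemma:formal}(iii) gives the other Betti number of total degree $m$.
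\end{proof}

\begin{remark}\label{rem:veryample}
Assume that $L$ is $(p+2)$-very ample, that is, every subscheme of length at most $p+3$ imposes independent conditions on $H^0(L)$. A $k$-very ample line bundle on an abelian surface has self-intersection at least $4k+6$ \cite{Te}, so $n\geq2p+7$. Let $L\equiv D_1+D_2$ be a decomposition into nonzero effective divisors. After translating $D_1$ and $D_2$, we may assume that $D_1+D_2\in|L|$ and that $Z:=D_1\cap D_2$ is finite. The Koszul resolution of $\I_Z$ shows that $H^1(\I_Z\* L)$ surjects onto $H^2(\O_S)$. Hence $Z$ has length at least $p+4$, and the hypotheses of Theorem \ref{thm:main} hold.
\end{remark}

\begin{remark}\label{rem:Mreg}
Let $L$ be globally generated, $0\leq p\leq n-3$ and $\F:=\w^{p+1}M_L\* L$. For every $\xi\in\Pic^0(S)$, the group $H^2(\F\*\xi)$ is dual to $H^0(\w^{n-2-p}M_L\*\xi)$, and it vanishes because $H^0(M_L\*\xi)=0$. Theorem \ref{thm:main} says that $H^1(\F\*\xi)$ vanishes outside the origin. Under its hypotheses $\F$ is therefore $M$-regular in the sense of \cite{PP}. Linearity of the syzygies of $S$ itself would require vanishing at the origin as well.
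\end{remark}

\begin{example}
Suppose that the N\'eron-Severi group of $S$ is generated by an ample class $H$, and let $L\equiv aH$ with $a\geq2$. Then $L$ is $(a-1)H^2$-connected, and Theorem \ref{thm:main} applies for $p\leq(a-1)H^2-4$. For a principal polarization this reads $p\leq2a-6$, twice the range $p\leq a-3$ of \cite{Pa}.
\end{example}

\subsection{Necessary conditions for the vanishing}
We keep the notation $\F=\w^{p+1}M_L\* L$ and $V=H^0(L)$.

\begin{proof}[Proof of Theorem \ref{thm:nec}]
(i) If $n<2p+4$, then $b_{p,2}(\eta)>0$ for all nontrivial $\eta$, by Lemma \ref{lemma:formal}(iii). Let $n=2p+4$. By Lemma \ref{lemma:formal} and Remark \ref{rem:Mreg}, we have $\chi(\F)=0$ and $H^2(\F\*\xi)=0$ for all $\xi\in\Pic^0(S)$. Hence the locus where $H^1(\F\*\xi)\neq0$ is locally defined by one determinant. It contains the origin, since $\w^{p+2}V$ injects into $H^0(\F)$ by \eqref{eq:wedge}. So it has positive dimension.

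(ii) Set $a:=L\cdot F$. We have $a\geq2$, since $L$ is globally generated, and $a\leq p+2<n$. By Lemma \ref{lemma:formal}(iv) we may assume $p=a-2$. Let $g:S\to E:=S/F$ be the quotient map and let $\K:=R^1g_*\F$. By \eqref{eq:wedge}, $\K$ is a quotient of the trivial bundle $\w^aV\* R^1g_*\O_S$. For $y\in E$ with fiber $F_y$, base change and Serre duality give
\[
\K(y)^\vee\simeq H^0(\w^{n-a}M_L|_{F_y})=\w^{n-a}H^0(L(-F_y))\subset\w^{n-a}V\simeq(\w^aV)^\vee.
\]
These subspaces are nonzero, as $h^0(L(-F_y))\geq n-a$, and their intersection over all $y$ is zero. Thus the globally generated sheaf $\K$ is not a trivial bundle, and so it has positive degree. Hence $H^0(\K\*\beta)\neq0$ for every $\beta\in\Pic^0(E)$. By the Leray spectral sequence $H^1(\F\* g^*\beta)\neq0$, and we can take $\eta=g^*\beta$ for any nontrivial $\beta$.
\end{proof}

\section{Syzygies on the degenerate abelian surface}\label{sec:deg}

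We recall what we need from \cite[\S 2]{KLM}. Let $E$ be an elliptic curve and $e\in E$ a nonzero point. There is a ruled surface $\pi:R\to E$ with two disjoint sections $\sigma_\infty$ and $\sigma_0$ having the following properties. Let $\nu:R\to S_0$ be the map that identifies $x\in\sigma_\infty$ with $x+e\in\sigma_0$, the sum being taken in the group $E$. Then $S_0$ has trivial dualizing sheaf and is the central fiber of a proper flat family $f:\mathcal S\to\DD$ over a disc. The total space carries a line bundle whose restrictions $L_t$ make the fibers $S_t$, $t\neq0$, into abelian surfaces of type $(1,n)$. The bundle $\nu^*L_0$ has degree one on the fibers of $\pi$, and
\[
\G:=\pi_*\nu^*L_0=A\oplus A',
\]
where $A$ and $A'$ are its restrictions to $\sigma_\infty$ and $\sigma_0$, both of degree $n$. Finally, $V:=H^0(L_0)$ is isomorphic to $H^0(A)$, and the map $V\to\G(x)$ is evaluation at the two points $x$ and $x-e$.

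For $n\geq4$ this map is surjective for all $x$, so $L_0$ is globally generated. Given $\beta\in\Pic^0(E)$, fix an isomorphism between $\beta$ and its translate by $e$. Gluing $\pi^*\beta$ by $\lambda\in\CC^*$ times this isomorphism, we obtain a line bundle $\eta_{\beta,\lambda}$ on $S_0$.

\begin{lemma}\label{lemma:S0}
If $2p\geq n-2$ and $\beta,\lambda$ are general, then
\[
H^0(\w^pM_{L_0}\* L_0\*\eta_{\beta,\lambda})=0.
\]
\end{lemma}

\begin{proof}
The sections of $L_0\*\eta_{\beta,\lambda}$ form a subspace
\[
U_\lambda\subset H^0(\G\*\beta)=H^0(A\*\beta)\oplus H^0(A'\*\beta),
\]
namely the graph of $\lambda$ times a fixed isomorphism from the first summand to the second. We have to show that the Koszul differential
\[
\w^pV\* U_\lambda\to\w^{p-1}V\* H^0(\Sym^2\G\*\beta)
\]
is injective. This is an open condition that also makes sense for $\lambda=0$, where $U_0=H^0(A\*\beta)$. For $\lambda=0$ the differential takes values in $\w^{p-1}V\* H^0(\G\* A\*\beta)$, and its kernel is $H^0(\w^pM_\G\* A\*\beta)$, where $M_\G$ is the kernel of $V\*\O_E\to\G$.

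The fiber of $M_\G$ at $x$ is $H^0(A(-D_x))$, where $D_x$ is the divisor formed by the points $x$ and $x-e$. Up to a twist by a line bundle, $M_\G$ is thus the pull-back of the Picard bundle on $\Pic^{n-2}(E)$ by the \'etale map $x\mapsto A(-D_x)$. The Picard bundle is the Fourier-Mukai transform of a line bundle \cite{Mu}, so it is simple, and hence stable on an elliptic curve. Therefore $M_\G$ is semistable, of rank $n-2$ and degree $-2n$. It follows that $\w^pM_\G\* A$ is zero or semistable of slope
\[
n-\frac{2np}{n-2}\leq0.
\]
Such a bundle has no sections after twisting by a general $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}(ii)]
All fibers of $f$ have $h^0(\O)=h^2(\O)=1$ and $\chi(\O)=0$. Hence $h^1(\O)$ is constant, and $H^1(\O_{\mathcal S})\to H^1(\O_{S_0})$ is surjective. The bundles $\eta_{\beta,\lambda}$ form a connected family containing $\O_{S_0}$, so they are exponentials of classes in $H^1(\O_{S_0})$. They therefore extend to line bundles on $\mathcal S$, with restrictions $\eta_t\in\Pic^0(S_t)$. Since $h^0(L_t)=n$ is constant, the bundles $M_{L_t}$ form a family near $t=0$. By Lemma \ref{lemma:S0} and semicontinuity,
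\[
H^0(\w^pM_{L_t}\* L_t\*\eta_t)=0\qquad\text{for }2p\geq n-2\text{ and }t\text{ small}.
\]
This condition is Zariski open, and the triples $(S,L,\eta)$ with $L$ of type $(1,n)$ form an irreducible family. So for a general triple $b_{p,1}(\eta)=b_{p,1}(\eta^{-1})=0$ whenever $2p\geq n-2$. By Lemma \ref{lemma:formal}(ii), $b_{p,2}(\eta)=0$ whenever $2p\leq n-4$. Thus, for every $p$, one of the two Betti numbers in Lemma \ref{lemma:formal}(iii) vanishes, and the formulas follow.
\end{proof}

The case lying between Theorems \ref{thm:main} and \ref{thm:nec}(i) remains open for special triples:

\begin{question}
Let $L$ be indecomposable and $n=2p+5$. Does $K_{p,2}(S,\eta;L)$ vanish for every nontrivial $\eta\in\Pic^0(S)$?
\end{question}

\end{document}
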